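\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\G}{\Gamma}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Mc}{\mathfrak{M}^c}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\gen}{\mathfrak{g}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SLZ}{\operatorname{SL}_2(\ZZ)}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title[Growth of denominators]{On the growth of denominators of modular
forms for noncongruence subgroups of $\SLZ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

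\begin{abstract}
We show that the denominators of a noncongruence modular form for a
subgroup of index $n$ grow, at some prime, at an exponential rate of at
least $1/(12n)$. This is optimal apart from the constant. Up to a power
of $\log n$, the same bound holds on average over the primes of any
coefficient field. For character groups of a congruence subgroup $\G^0$,
one may replace $n$ in the averaged bound by the index of $\G^0$.
\end{abstract}

\maketitle

\section{Introduction}

A congruence modular form with algebraic Fourier coefficients has
bounded denominators \cite[Theorem 3.52]{Shi71}. The computations of
Atkin and Swinnerton-Dyer \cite{ASD71} suggested that this property
characterizes congruence forms. Call $\G$ a \emph{character group} of
$\G^0$ if it is a normal subgroup with finite abelian quotient. Kurth
and Long \cite{KL09} proved the characterization for two families of
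character groups: those of type I(A) in $\G_0(M)$ with $M$ square-free,
and many of type II(A) in congruence subgroups of genus $1$. Calegari,
Dimitrov and Tang \cite{CDT25} later proved it for all subgroups of
finite index. This paper concerns how slowly the denominators of a
noncongruence form can grow.

Let $\G$ be a subgroup of $\SLZ$ of finite index $n$, and let
$T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Let $w$
be the least positive integer with $T^w\in\G$. Let $N$ be the
Wohlfahrt level, the least positive integer such that $\G$ contains all
conjugates of $T^N$. By a \emph{modular form} we mean one of integral
weight, holomorphic on the upper half plane and meromorphic at the cusps,
whose expansion
\[
 f=\sum_{r\in\frac1w\ZZ}a(r)q^r,\qquad q=e^{2\pi i\tau},
\]
has coefficients in a number field $K$. It is \emph{noncongruence} if it
is not modular for any congruence subgroup. For a place $v$ of $K$, let
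$|\cdot|_v$ extend the usual absolute value of $\Q_v$, and put
$\epsilon_v=[K_v:\Q_v]/[K:\Q]$. We measure denominators by
\[
 \rho_v(f)=\limsup_{r\to\infty}\frac{\log^+|a(r)|_v}{r}\quad(v\nmid\infty),
 \qquad h(f)=\sum_{v\nmid\infty}\epsilon_v\,\rho_v(f).
\]
The number $h(f)$ does not depend on the choice of $K$.

The theorem of \cite{CDT25} amounts to $h(f)>0$ for noncongruence $f$.
Guo \cite{Guo26} recently proved
$h(f)\gg_\varepsilon N^{-2-\varepsilon}$. He works with rational
coefficients, for which he also bounds the growth of the least common
denominator, and he notes that the method extends to number fields. He
compares the question to Lehmer's problem, the conjectural bound being
$h(f)\gg N^{-1}$. Our first result is a bound of this shape in terms of
the index.

\begin{theorem}\label{thm:local}
Let $f$ be a modular form for $\G$ with coefficients in $K$, and let
$\wp$ be a prime of $K$. Then either $\ord_\wp a(r)$ is bounded below, or
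\[
 \limsup_{r\to\infty}\frac{-\ord_\wp a(r)}{r}\ \ge\ \frac1{12n}.
\]
If $f$ is noncongruence, the second case occurs for some $\wp$. In
particular, a noncongruence form with rational coefficients has
$h(f)\ge(\log2)/(12n)$.
\end{theorem}

The bound on $h(f)$ given by Theorem \ref{thm:local} weakens as $[K:\Q]$
grows. The next results are uniform in $K$. The letters $c$ and $C$
denote positive absolute constants.

\begin{theorem}\label{thm:index}
Every noncongruence modular form $f$ for $\G$ satisfies
\[
 h(f)\ \ge\ \frac{c\,w}{n\,(\log 3n)^{12}}.
\]
\end{theorem}

\begin{theorem}\label{thm:char}
Let $\G^0$ be a congruence subgroup of index $n_0$. Every noncongruence
modular form $f$ for a character group of $\G^0$ satisfies
\[
 h(f)\ \ge\ \frac{c}{n_0\,(\log 3n_0)^{11}}.
\]
\end{theorem}

Thus $h(f)\gg M^{-1}(\log 3M)^{-12}$ for all character groups of
$\G_0(M)$ at once, whatever their type or index, and for every $M$. The
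levels $N$ are unbounded in such a family. Our method also sharpens the
factor $N^{-\varepsilon}$ in Guo's bound for $h(f)$.

\begin{theorem}\label{thm:level}
Every noncongruence modular form $f$ for $\G$ satisfies
$h(f)\ge N^{-2}\exp\bigl(-C\sqrt{\log\log 3N}\,\bigr)$.
\end{theorem}

Theorem \ref{thm:local} is optimal up to the constant, and Theorems
\ref{thm:index} and \ref{thm:char} are optimal up to the logarithms. To
see this, take a prime $m>5$ and
\[
 f=\bigl(\Delta(2m\tau)/\Delta(m\tau)\bigr)^{1/5}
  =q^{m/5}\prod_{i\ge1}(1+q^{mi})^{24/5}.
\]
This function belongs to a character group of $\G_0(2m)$ with
$n=15(m+1)$, and its coefficients lie in $\ZZ[1/5]$. The series
$(1+x)^{24/5}$ has $5$-adic radius of convergence $5^{-5/4}$, while
$\prod_{i\ge2}(1+x^i)^{\pm24/5}$ converges on a larger disc. So the upper
limit in Theorem \ref{thm:local} is $5/(4m)<25/n$, and
$h(f)<(25\log 5)/n$.

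If $\G$ has $s$ cusps, then $n\le2sN$. For rational coefficients, Theorem
\ref{thm:local} therefore gives the conjectural bound $h(f)\gg N^{-1}$
for groups with a bounded number of cusps. We do not prove that bound for
all groups. Nor do we know whether the logarithms in Theorems
\ref{thm:index} and \ref{thm:char} can be removed.

We use the theorem of \cite{CDT25} as an input. The rest of the proof of
Theorem \ref{thm:local} is local: a small growth rate makes the first
$O(n)$ coefficients of suitable functions integral, and a recursion
then makes all of them integral. The other theorems come from the
product formula applied to an interpolation determinant, in the manner
of Laurent \cite{Lau94}. The estimates of Section \ref{sec:det} are a
form of the holonomy bounds of \cite{CDT25} and \cite{BC22}, and the use
of the dilates $f(m\tau)$ there follows \cite{CDT25,Guo26}. The main new
point for Theorems \ref{thm:index} and \ref{thm:char} is that
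translation by $w/\ell$ makes the determinant highly divisible by
$\ell$. Congruences at auxiliary primes play a similar role in the work
of Dobrowolski \cite{Dob79} and Amoroso--Dvornicich \cite{AD00} on
Lehmer's problem. In the appendix we count the primes $\ell$ that must
be avoided.

\section{Growth rates of modular functions}\label{sec:rates}

Let $\M_\G$ be the field of modular functions for $\G$ with algebraic
Fourier coefficients. Let $\M$ be the union of these fields, and $\Mc$
the union over congruence subgroups. Write $g|\alpha=g\circ\alpha$. We
use the following standard consequences of the fact that modular curves
are covers of the $j$-line branched only over $0,1728,\infty$
(cf.\ \cite{ASD71} and \cite[Appendix]{KL09}).

The extension $\M/\Qb(j)$ is Galois. Its finite subextensions are the
fields $\M_\G$, of degree $[\SLZ:\pm\G]$. Both $\M$ and $\Mc$ are stable
under $\operatorname{GL}_2^+(\Q)$. The group $\Gal(\Qb/\Q)$ acts on $\M$
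through the coefficients and preserves cusp widths. The functions in $\M$
that are holomorphic on the upper half plane form the integral closure
$A$ of $\Qb[j]$. Each $g\in A$ has coefficients in a number field. By
Eisenstein's theorem they are integral at almost all places, and every
$\rho_v(g)$ is finite.

For a finite subextension $F$, let $\mu(F)=[F:\Qb(j)]$ and let $w(F)$ be
the width of the cusp $\infty$. A ramification index is at most the
degree, so
\begin{equation}\label{eq:ratio}
 F\subset F'\quad\Longrightarrow\quad w(F)/\mu(F)\ge w(F')/\mu(F').
\end{equation}
For any subextension $F$ and any finite place $v$ of $\Qb$, put
$\rho_v(F)=\sup_{g\in A\cap F}\rho_v(g)$.

\begin{theorem}[{\cite[Theorem 1.0.1 and Remark 6.3.1]{CDT25}}]\label{thm:CDT}
If the coefficients of $g\in A$ are algebraic integers, then $g\in\Mc$.
\end{theorem}

\begin{lemma}\label{lem:rates}
Let $g\in A$.
\begin{enumerate}
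\item For rational $a>0$ and $b$, we have
$\rho_v(g(a\tau+b))=\rho_v(g)/a$.
\item If $F$ is generated over $\Qb(j)$ by $S\subset A$, then
$\rho_v(F)=\sup_{u\in S}\rho_v(u)$.
\item If $\rho_v(g)=0$, the coefficients of $g$ are bounded at $v$.
Moreover, $\rho_v(g)=0$ for all $v$ if and only if $g\in\Mc$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear. For (2), let $\rho$ be the supremum. An element of
$A\cap F$ is a quotient of polynomials in $j$ and finitely many elements
of $S$. These are Laurent series in some $t=q^{1/m}$. On a closed disc
inside $|t|_v<e^{-\rho/m}$, the convergent Laurent series with finite
polar part form a principal ideal domain. Our element lies in its
fraction field and is integral over it, hence lies in it.

For (3), multiply $g$ by a positive integer so that it is integral over
$\overline{\ZZ}[j]$. If $\rho_v(g)=0$, the Gauss norm of $g$ on
$|q|_v=R<1$ is finite. The integral equation bounds it by $R^{-\kappa}$
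with $\kappa$ independent of $R$. Letting $R\to1$ shows that the
coefficients are $v$-integral. The last claim now follows from Theorem
\ref{thm:CDT} and \cite[Theorem 3.52]{Shi71}.
\end{proof}

We say that an element of $A$, or a subextension of $\M$, is
\emph{dominated by $f$} if its rate at every $v$ is at most $\rho_v(f)$.
By Lemma \ref{lem:rates}, this property is preserved by rational
translations, by integral dilations, by composita, and by adjoining
congruence functions.

We now reduce to weight $0$. The series
$\vartheta=\sum_{a,b\in\ZZ}q^{a^2+ab+b^2}$ has weight $1$ for $\G_1(3)$.
Given a modular form $f$ for $\G$, choose integers $i\ge0$ and $k$ so
that
\begin{equation}\label{eq:g}
 g=f\,\vartheta^i\Delta^{-k}\in A\cap\M_{\G\cap\G_1(3)}.
\end{equation}
Both $\vartheta$ and $\Delta/q$ are units of $\ZZ[[q]]$. So $f$ and $g$
have the same rates, and they are bounded at the same places. Also $f$
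is congruence if and only if $g$ is. The group $\G_1(3)$ has index $8$
and contains no $-T^b$. Hence $\M_{\G\cap\G_1(3)}$ has degree at most
$4n$ and width $w$ at $\infty$, and all its cusp widths divide $3N$.

\section{Subgroups of given index, one prime at a time}\label{sec:local}

Let $g\in A$ have coefficients in $K$. In this section $\mu$ and $w$
denote the degree and the width of $\Qb(j,g)$. Let $v$ be a place of $K$
above $p$, and let $\OO\subset K_v$ be the valuation ring, with
uniformizer $\varpi$. Put $B=2\mu$. Until the proof of Theorem
\ref{thm:local} we assume
\begin{equation}\label{eq:small}
 \mu\ge2,\qquad p\nmid w,\qquad \rho_v(g)<\frac wB\log|\varpi|^{-1}.
\end{equation}
Our goal is to show that $g$ is bounded at $v$.

The field $K(j,g)$ embeds in $K((t))$, where $t=q^{1/w}$. So it is the
function field of a smooth projective geometrically connected curve with
a rational cusp $P$, at which $t$ is a formal parameter. Let $X$ be this
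curve over $K_v$, and $\gen$ its genus. The genus formula gives
$2\gen\le1+\mu/6$. Therefore
\[
 a:=\max(1,2\gen)\le\mu/2 .
\]
We expand in $x=j^{-1/w}\in t+t^2\ZZ_p[[t]]$. This change of variable
preserves boundedness of coefficients, and convergence on discs of
radius less than $1$.

Let $\cC$ be either $0$ or the divisor $\cC_1=(j)_\infty-wP$, which has
degree $\mu-w$. We write $L(\cdot)$ for Riemann--Roch spaces over $K_v$.

\begin{lemma}\label{lem:sturm}
Let $\beta=\sum_{i\ge0}b_ix^i$ be one of the following:
\begin{enumerate}
\item $x^m\varphi$ with $\varphi\in L(mP-\cC)$, in which case put
$z=m-\deg\cC$;
\item $\omega/dx$ with $\omega$ a differential of divisor $\ge-\cC$, in
which case put $z=2\gen-2+\deg\cC$.
\end{enumerate}
If $b_0,\dots,b_z\in\OO$, then $b_0,\dots,b_B\in\OO$.
\end{lemma}

\begin{proof}
Choose $R\in|\CC_p^\times|$ with $|\varpi|^{1/B}<R<e^{-\rho_v(g)/w}$. By
Lemma \ref{lem:rates}, all functions on $X$ with poles only at the cusps
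converge on $0<|x|\le R$. They define an analytic map $\iota$ from this
punctured disc to the complement of the cusps, with
$j\circ\iota=x^{-w}$. In particular $\iota$ is a local isomorphism.

We claim that $\iota$ is injective. If $\iota(x_1)=\iota(x_2)$, then
$x_2=\zeta x_1$ with $\zeta^w=1$. The map $j$ is unramified at
$\iota(x_1)$, because $|j|>1$ there. So $\iota(\zeta x)=\iota(x)$ near
$x_1$, and hence everywhere. Then all expansions are invariant under
$x\mapsto\zeta x$. Since $x$ is a parameter at $P$, this forces
$\zeta=1$.

It follows that a nonzero $\beta$ has no poles and at most $z$ zeros in
$|x|\le R$. By the Weierstrass preparation theorem, $\max_i|b_i|R^i$ is
attained at some $i\le z$, and so is at most $1$. For $i\le B$ we get
$|b_i|\le R^{-B}<|\varpi|^{-1}$, that is, $b_i\in\OO$.
\end{proof}

\begin{lemma}\label{lem:monic}
If $a+\deg\cC\le m\le B$, there is $\varphi\in L(mP-\cC)$ with
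$x^m\varphi=1+b_1x+\cdots$ and $b_1,\dots,b_B\in\OO$.
\end{lemma}

\begin{proof}
Let $\omega_\nu=\sum_{i\ge1}c_{\nu,i}x^{i-1}dx$ run through a basis,
possibly empty, of the differentials of divisor $\ge-\cC$. The matrix
$(c_{\nu,i})$ with $i\le2\gen-1+\deg\cC$ has independent rows. Choose
columns $i_\nu$ giving a maximal minor of largest absolute value, and
change the basis so that these columns form the identity matrix. By
Cramer's rule the whole matrix is then integral. By Lemma
\ref{lem:sturm}, $c_{\nu,m}\in\OO$.

The polar part
\[
 x^{-m}-\sum_\nu c_{\nu,m}x^{-i_\nu}
\]
has residue $0$ against every $\omega_\nu$, and every $i_\nu$ is less
than $m$. By Serre duality it is the polar part at $P$ of some
$\varphi\in L(mP-\cC)$. If $\cC=0$, we normalize the constant term of
$\varphi$ to be $0$. In both cases Lemma \ref{lem:sturm} applies to
$\varphi$.
\end{proof}

For $0\le m\le B$, let $\cA_m$ be the set of $\varphi\in L(mP)$ such that
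$x^m\varphi=\sum b_ix^i$ has $b_0,\dots,b_m\in\OO$. By Lemma
\ref{lem:sturm} we then have $b_0,\dots,b_B\in\OO$. Hence
$\cA_m\cA_{m'}\subset\cA_{m+m'}$ whenever $m+m'\le B$. The elements of
$\cA_m$ with $b_0=0$ form $\cA_{m-1}$. Call $\varphi\in\cA_m$
\emph{monic} if $b_0=1$.

Lemma \ref{lem:monic} gives monic elements of $\cA_m$ for $a\le m\le B$.
Applied to $\cC_1$ and $m_0=a+\mu-w$, it also gives a monic
$\psi\in\cA_{m_0}$ vanishing on $\cC_1$. Since $m_0+w\le B$, the function
$j\psi=x^{-w}\psi$ is a monic element of $\cA_{m_0+w}$.

\begin{lemma}\label{lem:persist}
Under \eqref{eq:small}, the coefficients of $g$ are bounded at $v$.
\end{lemma}

\begin{proof}
We show by induction on $\nu$ that $b_\nu\in\OO$ for all $m\le B$ and all
$\varphi\in\cA_m$. This holds for $\nu=0$. Assume it for all indices less
than $\nu$.

If $\varphi\in\cA_m$ has $b_0=0$, then its coefficient $b_\nu$ is the
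coefficient $b_{\nu-1}$ of an element of $\cA_{m-1}$, and so is integral.
Thus for $a\le m\le B$, all monic elements of $\cA_m$ give the same class
$e_m\in K_v/\OO$ of $b_\nu$. Multiplying monic elements gives
\[
 e_{m+m'}=e_m+e_{m'}\qquad(m,m'\ge a,\ m+m'\le B).
\]
Put $e=e_{a+1}-e_a$. Since $3a\le B$, we have $e_{m+1}+e_a=e_m+e_{a+1}$
for $a\le m<2a$. So $e_m=e_a+(m-a)e$ for $a\le m\le2a$, and $e_{2a}=2e_a$
gives $e_a=ae$. By additivity, $e_m=me$ for $a\le m\le B$.

Now $\psi$ and $j\psi$ have the same coefficients $b_i$, so $we=0$. As
$p\nmid w$, every $e_m$ vanishes. This proves the claim for $m\ge a$. For
$m<a$, multiply $\varphi$ by a monic element of $\cA_a$, which does not
change $b_\nu$ modulo $\OO$. The induction is complete.

The ring of functions regular away from $P$ is spanned by $L((a-1)P)$
and by products of monic elements of $\cA_a,\dots,\cA_{2a-1}$. So all its
elements have bounded coefficients. It contains $g\psi^k$ for large $k$,
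and $\psi$ is a unit of $\OO((x))$. Hence $g$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $v$ be the place of $\wp$, and let $g$ be as in \eqref{eq:g}, so
that $\mu\le4n$. Suppose that $g$ is unbounded at $v$. Let $p^k$ be the
exact power of $p$ dividing the width of $\Qb(j,g)$, and put
$g_1=g(p^k\tau)$. The width of $\Qb(j,g_1)$ is prime to $p$. Its degree
$\mu_1$ is the degree of $g$ over $\Qb(j(\tau/p^k))$. The modular equation
of level $p^k$ gives $\mu_1\le\frac32p^k\mu$.

Since $g_1$ is unbounded, $\mu_1\ge2$ and the last inequality of
\eqref{eq:small} fails for $g_1$. Therefore
\[
 \rho_v(f)=p^k\rho_v(g_1)\ge\frac{p^k}{2\mu_1}\log|\varpi|^{-1}
 \ge\frac1{12n}\log|\varpi|^{-1}.
\]
This is the stated inequality. If $f$ is noncongruence, some $\rho_v(f)$
is positive by Lemma \ref{lem:rates}.
\end{proof}

\section{Subgroups of given level}\label{sec:det}

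Let $Z\subset\M$ be a finite extension of $\Qb(j)$ dominated by $f$. Write
$\mu=\mu(Z)$, $w=w(Z)$ and $t=q^{1/w}$. Fix a basis
$u_1,\dots,u_\mu\in A$ of $Z$ over $\Qb(j)$, and enlarge $K$ to contain
all their coefficients. For $k\ge1$, consider the $Q=k\mu$ linearly
independent forms of weight $12k$
\begin{equation}\label{eq:forms}
 \Delta^kj^su_\nu\qquad(0\le s<k,\ 1\le\nu\le\mu).
\end{equation}
In this construction $k\to\infty$, and $O(\cdot)$ may depend on all the
other data.

The functions $j^su_\nu$ lie in $L\bigl((k+k_0)(j)_\infty\bigr)$ for a
fixed $k_0$. So the $t$-orders $m_1<\dots<m_Q$ that occur in the span of
\eqref{eq:forms} lie between $-k_0w$ and $Q+k_0(\mu-w)$. Hence
$m_i=i+O(1)$ and $\sum m_i=Q^2/2+O(Q)$.

Let $\cD_k\in K^\times$ be the determinant of the coefficients of
$t^{m_1},\dots,t^{m_Q}$ in the forms \eqref{eq:forms}, and put
\[
 \lambda_v=\limsup_{k\to\infty}\frac2{Q^2}\log|\cD_k|_v .
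\]
Let $S$ be any finite set of places containing the infinite places and
those at which some $u_\nu$ is not integral. The product formula gives
\begin{equation}\label{eq:product}
 \sum_{v\in S}\epsilon_v\lambda_v\ge0 .
\end{equation}

\begin{lemma}\label{lem:det}
\begin{enumerate}
\item If $v$ is finite, then $\lambda_v\le\rho_v(f)/w$.
\item If $v$ is infinite, then $\lambda_v\le C\log(2\mu)/\mu$.
\item If $v$ is infinite and all cusp widths of $Z$ divide $N'$, then
\[
 \lambda_v\le \frac{C\log(2N')}{\mu}-\frac{\pi}{wN'^2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Delta^kj^s=\Delta^{k-s}E_4^{3s}\in\ZZ[[q]]$. So at a finite
place, for each $\varepsilon>0$, the coefficient of $t^m$ in
\eqref{eq:forms} is $O(e^{(\rho_v(f)+\varepsilon)m/w})$, uniformly in $k$
and $s$. This gives (1).

Let $v$ be infinite. Replacing $Z$ by a conjugate, we may assume that $v$
is given by the inclusion $K\subset\CC$. Declare the forms
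\eqref{eq:forms} orthonormal. Their span has an orthonormal basis
$\Psi_i=c_it^{m_i}+\cdots$, and $|\cD_k|=\prod|c_i|$. On the line
$\operatorname{Im}\tau=y\le1/2$, both $|\Delta|$ and $|E_4^3|$ are at
most $y^{-C_0}$ with $C_0$ absolute. So on this line $|\Psi_i|\le H$,
where
\[
 \log H=C_0k\log(1/y)+O(\log Q).
\]
Cauchy's inequality gives $|c_i|\le He^{2\pi m_iy/w}$. Taking
$y=1/(2\mu)$ proves (2).

For (3), take $y=1/(4N'^2)$. We keep Cauchy's inequality for the $O(1)$
indices with $m_i<0$, and suppose now that $m_i\ge0$. By the maximum
principle,
\[
 |\Psi_i(\tau)|\le H\exp\bigl(-2\pi m_i(\operatorname{Im}\tau-y)/w\bigr)
 \qquad(\operatorname{Im}\tau\ge y).
\]
For $b\in\ZZ$, the form $\Psi_i$ is modular under
$\gamma=T^b\left(\begin{smallmatrix}1&0\\N'&1\end{smallmatrix}\right)T^{-b}$.
Suppose that $\operatorname{Im}\tau=y$ and
$|\operatorname{Re}\tau-b+1/N'|\le y$. The automorphy factor of $\gamma$
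then has absolute value between $N'y$ and $\sqrt2N'y$. So
$\operatorname{Im}\gamma\tau\ge1/(2N'^2y)$, and
\[
 \log|\Psi_i(\tau)|\le\log H+12k\log\frac1y
 -\frac{2\pi m_i}{w}\Bigl(\frac1{2N'^2y}-y\Bigr).
\]
Such points make up a proportion $2y$ of the line. By Jensen's
inequality, $\log|c_i|-2\pi m_iy/w$ is at most the mean of $\log|\Psi_i|$
on the line. Since $N'^{-2}-2y^2-y\ge\frac12N'^{-2}$, we obtain
\[
 \log|c_i|\le\log H+12k\log\frac1y-\frac{\pi m_i}{wN'^2}.
\]
Summing over $i$ proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}]
Let $g$ be as in \eqref{eq:g}. For an integer $e\ge1$, put
$N'=3\cdot6^eN$ and
\[
 Z=\M_{\G(N')}\bigl(g(m\tau):m\mid6^e\bigr).
\]
This field is dominated by $f$. Let $U$ be an integral nilpotent matrix
and let $m\mid 6^e$. Conjugating $1+N'U$ by $\operatorname{diag}(m,1)$
gives $1+3NU'$ with $U'$ integral and nilpotent, and this matrix fixes
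$g$. So all cusp widths of $Z$ equal $N'$.

Choose $v$ with $\rho_v(g)>0$, and adjoin the $(e+1)^2$ functions
$g(m\tau)$ to $\Mc$ in decreasing order of $m$. The rate at $v$ increases
strictly at each step, so each step is a proper extension by Lemma
\ref{lem:rates}. Hence $\mu(Z)\ge2^{e^2}N'^3/4$. Now \eqref{eq:product}
and Lemma \ref{lem:det} give
\[
 h(f)\ge N'^{-2}\bigl(\pi-4C\,2^{-e^2}\log(2N')\bigr).
\]
The bracket exceeds $1$ for some $e\ll\sqrt{\log\log3N}$.
\end{proof}

\section{Subgroups of given index, over any number field}\label{sec:index}

We begin with a better estimate for $\cD_k$ at an auxiliary prime.

\begin{prop}\label{prop:gain}
Let $\ell$ be a prime, $w_1$ a positive integer prime to $\ell$, and
$\sigma$ the translation by $w_1/\ell$. Let $F\subset Z$ be finite
extensions of $\Qb(j)$ in $\M$, with $j|\sigma\in F$ and $D=[Z:F]\ge2$.
Suppose that $Z$ is spanned over $\Qb(j)$ by products
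$g'\cdot(g|\sigma)$ such that
\begin{enumerate}
\item $g,g'\in A$ are dominated by $f$, and $g$ is a series in
$q^{1/w_1}$;
\item $g'\,d^ig/dj^i\in F$ for all $i\ge0$.
\end{enumerate}
Then
\[
 h(f)\ge\frac{w(Z)}{\mu(F)}
 \Bigl(\frac{\log\ell}{12\ell}-\frac{C\log(2D\mu(F))}{D}\Bigr).
\]
\end{prop}

\begin{proof}
The field $Z$ is dominated by $f$. Form $\cD_k$ using a basis of such
products. Enlarge $K$ to contain $\zeta=e^{2\pi i/\ell}$ and the
coefficients of their factors. By \eqref{eq:product} and Lemma
\ref{lem:det}, it suffices to prove that
\begin{equation}\label{eq:gain}
 \lambda_v\le\frac{\rho_v(f)}{w(Z)}-\frac{\log\ell}{12(\ell-1)\mu(F)}
 \qquad(v\mid\ell).
\end{equation}
Fix $\varepsilon>0$. We use the Gauss norm
\[
 \Bigl\|\sum b(r)q^r\Bigr\|=\sup_r|b(r)|_v\,e^{-(\rho_v(f)+\varepsilon)r}.
\]

Put $x=j^{-1/w_1}\in q^{1/w_1}(1+q\ZZ_\ell[[q]])$ and
$\delta=(j|\sigma)/j-1$. The translation $\sigma$ multiplies $q^{1/w_1}$
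by $\zeta$. So $1+\delta$ and $(x|\sigma)/x$ are congruent to $1$ modulo
$1-\zeta$ in $\ZZ_\ell[\zeta][[q]]$. Since $\ell\nmid w_1$, it follows
that $(x|\sigma)/x$ is the binomial series $(1+\delta)^{-1/w_1}$. Writing
$g=\sum c_mx^m$, we obtain Taylor's formula
\[
 g|\sigma=\sum_{i\ge0}\delta^i\,\partial_ig,\qquad
 \partial_ig=\frac{j^i}{i!}\frac{d^ig}{dj^i}
 =\sum_m\binom{-m/w_1}{i}c_mx^m .
\]
The binomial coefficients lie in $\ZZ_\ell$, so
$\|\partial_ig\|\le\|g\|$. Thus each form \eqref{eq:forms} is a
convergent sum
\begin{equation}\label{eq:taylor}
 \sum_{i\ge0}\Delta^k\cdot j^s\delta^ig'\partial_ig,
\end{equation}
whose $i$th term has norm $O(\ell^{-i/(\ell-1)})$, uniformly in $k$ and
$s$.

The functions $j^s\delta^ig'\partial_ig$ belong to $F$. We bound their
poles on the curve of $F$. The derivation $j(j-1728)\,d/dj$ preserves
$A$, because $j(j-1728)/(dj/d\tau)$ is holomorphic. By induction,
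$(j-1728)^i\partial_ig\in A$. Also $\partial_i$ is a polynomial in
$j\,d/dj$, so it does not increase the order of a pole at any cusp.
Therefore, for $i<I$, these functions lie in
\[
 L\Bigl((k+O(1))(j)_\infty+
 I\bigl((j|\sigma)_\infty+(j)_0+(j-1728)_0\bigr)\Bigr).
\]
The function $j|\sigma$ has the same degree as $j$, by the symmetry of
the modular equation of level $\ell^2$. So this space has dimension
\[
 N_I\le(k+3I)\mu(F)+O(1)\le Q/2+3I\mu(F)+O(1).
\]

Substitute \eqref{eq:taylor} in the $Q$ rows of $\cD_k$ and expand by
multilinearity. Each resulting determinant corresponds to a choice of
indices $i_1,\dots,i_Q$. It vanishes unless, for every $I$, at most $N_I$
of these indices are less than $I$. If it does not vanish, then
\[
 i_1+\dots+i_Q\ge\sum_{I\ge1}\max(0,Q-N_I)\ge\frac{Q^2}{24\mu(F)}-O(Q).
\]
The ultrametric inequality now gives
\[
 \log|\cD_k|_v\le\frac{\rho_v(f)+\varepsilon}{w(Z)}\cdot\frac{Q^2}2
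 -\frac{\log\ell}{\ell-1}\cdot\frac{Q^2}{24\mu(F)}+O(Q).
\]
This proves \eqref{eq:gain}.
\end{proof}

To apply the proposition we need $D$ to be large while $\mu(F)$ stays
small. As we work in weight $0$, we take all groups in the following
lemmas to contain $-1$. Write $\G^c$ for the congruence closure of $\G$,
and $\G^*$ for the largest normal subgroup of $\SLZ$ contained in $\G$.
Call a prime $\ell$ \emph{good} for $\G$, or for $\M_\G$, if $\ell\ge5$
and $\G^*$ maps onto $\SL_2(\F_\ell)$.

Let $\ell$ be good. A closed subgroup of $\SL_2(\ZZ_\ell)$ that maps onto
$\SL_2(\F_\ell)$ is the whole group \cite[IV, 3.4, Lemma 3]{Ser68}. So
$\G^*$ is dense in $\SL_2(\ZZ_\ell)$, and the latter group is
topologically perfect. The closure of $\G^*$ in $\SL_2(\widehat\ZZ)$ is
normal. Taking commutators, we see that it contains the factor
$\SL_2(\ZZ_\ell)$. Hence $(\G^*)^c$ and $\G^c$ have level prime to
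$\ell$.

The next lemma is modelled on the arguments of Serre and Berger
\cite{Tho89,Ber94} and of \cite[\S4]{CDT25}. We deduce it from Theorem
\ref{thm:CDT}.

\begin{lemma}\label{lem:disjoint}
Let $\ell$ be good for $\G$, and let $E=\M_{\G^*}\Mc$. Let $\sigma$ be
the translation by a rational number of exact denominator $\ell$. Then
$E$ and $E|\sigma$ are linearly disjoint over $\Mc$.
\end{lemma}

\begin{proof}
Both fields are finite Galois extensions of $\Mc$. So it suffices to show
that $E'=E\cap(E|\sigma)$ equals $\Mc$. Choose $M$ prime to $\ell$ with
$\G(M)\subset(\G^*)^c$. Every Galois extension of $\Mc$ inside $E$ has
the form $\M_{\G'}\Mc$ with $\G'$ normal in $(\G^*)^c$, and so is stable
under $\G(M)$. Applying this to $E'$ and $E'|\sigma^{-1}$, we find that
$E'$ is stable under the group $J$ generated by $\G(M)$ and
$\sigma^{-1}\G(M)\sigma$.

The group $J$ lies in the kernel $J_M$ of
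$\SL_2(\ZZ[1/\ell])\to\SL_2(\ZZ/M\ZZ)$. Its closure in $\SL_2(\Q_\ell)$
contains the maximal subgroup $\SL_2(\ZZ_\ell)$, and also the
nonintegral matrix
$\sigma^{-1}\left(\begin{smallmatrix}1&0\\M&1\end{smallmatrix}\right)\sigma$.
So $J$ is dense. Since $J$ contains $\G(M)=J_M\cap\SL_2(\ZZ_\ell)$, it
follows that $J=J_M$.

In particular $E'$ is stable under $\tau\mapsto\ell^{2k}\tau$ for some
$k\ge1$. By Lemma \ref{lem:rates}, each of the finite numbers
$\rho_v(E')$ equals $\ell^{-2k}\rho_v(E')$. So they all vanish, and
$E'=\Mc$.
\end{proof}

For a group $\Lambda$, put
\[
 \Lambda[\ell]=\Bigl\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\Lambda:
 \ \ell^2\mid c,\ \ a\equiv d\bmod\ell\Bigr\}.
\]
This is a subgroup of index less than $\ell^3$.

\begin{lemma}\label{lem:normal}
Let $\Lambda$ be a congruence subgroup of level prime to $\ell$ that
contains $T^{w_1}$. Then the translation $\sigma$ by $w_1/\ell$
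normalizes $\Lambda[\ell]$.
\end{lemma}

\begin{proof}
With $\beta=\pm w_1/\ell$, we have
\[
 \sigma^{\pm1}\begin{pmatrix}a&b\\c&d\end{pmatrix}\sigma^{\mp1}
 =\begin{pmatrix}a+\beta c&b+\beta(d-a)-\beta^2c\\c&d-\beta c\end{pmatrix}.
\]
So $\sigma$ normalizes $\SLZ[\ell]$. Modulo the level of $\Lambda$, the
matrix $\sigma$ is a power of $T^{w_1}$.
\end{proof}

\begin{lemma}\label{lem:amplify}
Suppose that $\G$ is a maximal proper subgroup of $\G^c$. Put $F=\M_\G$,
and let $\ell\nmid w(F)$ be good for $\G$. Then there is a finite
extension $F_0$ of $F$ in $\M$, with the same width and the same rates
$\rho_v$, such that
\[
 \mu(F_0)\le\ell^4\mu(F),\qquad [F_0\Mc:\Mc]\ge\ell .
\]
\end{lemma}

\begin{proof}
Let $\widetilde F$ be the Galois closure of $F$ over $\M_{\G^c}$. Its
group $G$ is a primitive permutation group of degree $d=[\G^c:\G]$. Let
$\sigma$ be the translation by $w(F)/\ell$, and put
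$E_i=(\widetilde F\Mc)|\sigma^i$. These fields depend only on $i$ modulo
$\ell$. By Lemma \ref{lem:disjoint}, any two of $E_0,\dots,E_{\ell-1}$
are linearly disjoint over $\Mc$.

Let $H_i$ be the image in $G$ of $\Gal(\M/\Mc E_1\cdots E_i)$. Thus
$H_0\cong\Gal(E_0/\Mc)$ is nontrivial and $H_\ell$ is trivial. By Lemma
\ref{lem:normal}, the group $\G^c[\ell]$ stabilizes every $E_i$. It maps
onto $G$, because $\G^*$ maps onto $\SL_2(\ZZ/\ell^2\ZZ)$. So each $H_i$
is normal in $G$, and is therefore trivial or transitive. Let $s_0$ be
least with $H_{s_0}$ trivial. For $i<s_0$, adjoining $F$ to
$\Mc E_1\cdots E_i$ gives an extension of degree $d$. Adjoining the
translates in decreasing order, we deduce that
\begin{equation}\label{eq:indep}
 \bigl[\Mc F\,(F|\sigma)\cdots(F|\sigma^{s-1}):\Mc\bigr]=d^s
 \qquad(1\le s\le s_0).
\end{equation}

We claim that $d^{s_0}\ge\ell$. This is clear if $s_0=\ell$, so let
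$s_0<\ell$. The field $E'=E_1\cdots E_{s_0}$ contains $E_0$. So it is
stable under $\sigma^{-1}$ and contains every $E_i$. The normal subgroups
$\Gal(E'/E_i)$ of $\Gal(E'/\Mc)$, for $1\le i\le s_0$, each map onto
$H_0$. Their iterated commutator lies in their intersection, which is
trivial. Hence $H_0$ is nilpotent. Its centre is a nontrivial normal
subgroup of $G$, and so is transitive. It follows that $H_0$ is abelian
of order $d$. Then $\Gal(E'/\Mc)$ is abelian of order at most $d^{s_0}$,
and the fields $E_i$ provide $\ell$ distinct characters of it. This
proves the claim.

Now let $s\le s_0$ be least with $d^s\ge\ell$, and put
\[
 F_0=\M_{\G^c[\ell]}\,F\,(F|\sigma)\cdots(F|\sigma^{s-1}).
\]
The field $\M_{\G^c[\ell]}$ is stable under $\sigma$, so each
$F|\sigma^i$ generates an extension of it of degree at most $d$. Hence
$\mu(F_0)\le\ell^3d^{s-1}\mu(F)\le\ell^4\mu(F)$. The field $F_0$ contains
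$F$ and is fixed by $T^{w(F)}$, so it has the same width. The remaining
claims follow from Lemma \ref{lem:rates} and \eqref{eq:indep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Let $g$ be as in \eqref{eq:g}, and let $\G_g$ be its stabilizer in
$\SLZ$. Choose a maximal proper subgroup $\G'$ of $\G_g^c$ containing
$\G_g$. Its congruence closure is $\G_g^c$. The field $\M_{\G'}$ is
dominated by $f$. By \eqref{eq:ratio}, its degree $\mu_1\le4n$ and its
width $w_1$ satisfy $w_1/\mu_1\ge w/(4n)$.

Put $Y=C_1(\log3n)^2$, where $C_1$ is a large absolute constant. Until
$C_1$ is fixed, implied constants are absolute and do not depend on it.
By Proposition \ref{prop:good}, only $O(\log3n)$ primes divide $w_1$ or
fail to be good for $\G'$. By Chebyshev's estimates, there is a good
prime $\ell_1\nmid w_1$ in $[Y,2Y]$. Lemma \ref{lem:amplify} gives a
field $F_0$, dominated by $f$ and of width $w_1$, with
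\[
 \mu(F_0)\le16Y^4\mu_1,\qquad[F_0\Mc:\Mc]\ge Y .
\]

Let $\ell$ be the least prime that is good for $F_0$ and does not divide
$w_1$. By the same count,
\begin{equation}\label{eq:ell}
 \ell/\log\ell\ll\log(nY).
\end{equation}
Let $\sigma$ be the translation by $w_1/\ell$, and put
\[
 F=F_0(j|\sigma),\qquad Z=F_0\cdot(F_0|\sigma).
\]
Then $\mu(F)\le\ell(\ell+1)\mu(F_0)$ and $w(Z)=w_1$. By Lemma
\ref{lem:disjoint},
\[
 D=[Z:F]\ge[Z\Mc:F_0\Mc]=[F_0\Mc:\Mc]\ge Y.
\]
The field $Z$ is spanned by the products of an element of $A\cap F$ and
an element of $(A\cap F_0)|\sigma$. So Proposition \ref{prop:gain}
applies.

The quantity $\log(2D\mu(F))/D$ decreases with $D$, and so is
$O(\log(nY)/Y)$. In view of \eqref{eq:ell}, we can fix $C_1$ so large
that
\begin{equation}\label{eq:half}
 \frac{C\log(2D\mu(F))}{D}\le\frac{\log\ell}{24\ell}.
\end{equation}
Then $\ell\ll(\log3n)^{5/4}$, and we conclude that
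\[
 h(f)\ge\frac{w_1\log\ell}{24\,\ell\,\mu(F)}
 \gg\frac{w_1}{\mu_1Y^4\ell^3}\gg\frac{w}{n(\log3n)^{12}}. \qedhere
\]
\end{proof}

\section{Character groups of congruence subgroups}\label{sec:char}

For character groups we can take the field $F$ of Proposition
\ref{prop:gain} to consist of congruence functions. This removes the
order of $\G^0/\G$ from the bound.

\begin{lemma}\label{lem:goodchar}
A prime that is good for $\Lambda$ is good for every character group of
$\Lambda$.
\end{lemma}

\begin{proof}
A character group of $\Lambda$ contains the commutator subgroup of
$\Lambda^*$. This subgroup is normal in $\SLZ$, and it maps onto the
perfect group $\SL_2(\F_\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Let $g$ be as in \eqref{eq:g}. Put $\Lambda_0=\pm(\G^0\cap\G_1(3))$,
which has index at most $4n_0$. The field $\M_{\Lambda_0}(g)$ is abelian
over $\M_{\Lambda_0}$. So it is generated by eigenfunctions of
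$\Lambda_0$ that lie in $A$ and have characters of prime power order.
One of them, say $g_0$, is not in $\Mc$. It is dominated by $f$. If its
character has order $p^e$, then $g_0$ is a series in $q^{1/w_1}$, where
$w_1=p^e\,w(\M_{\Lambda_0})$. Note that $w_1$ has $O(\log3n_0)$ distinct
prime factors.

Put $Y=C_1(\log3n_0)^2$. As before, choose a prime $\ell_1\nmid w_1$ in
$[Y,2Y]$ that is good for $\Lambda_0$, and put
$\Lambda=\Lambda_0[\ell_1]$. By Lemma \ref{lem:normal}, the functions
\[
 g_i=g_0(\tau+iw_1/\ell_1)\qquad(0\le i<\ell_1)
\]
are eigenfunctions of $\Lambda$. Let $\mathcal G$ be the finite group
generated by their characters. For each $\chi\in\mathcal G$, choose a
monomial $g_\chi\in A$ in the $g_i$ with character $\chi$. The group
$\Gal(\M/\Mc)$ acts on $g_\chi$ through a character $\overline\chi$, and
$\chi\mapsto\overline\chi$ is a homomorphism. By Lemmas
\ref{lem:disjoint} and \ref{lem:goodchar}, the fields $\Mc(g_i)$ are
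distinct. So this homomorphism takes at least $\ell_1$ values.

Let $\ell$ be the least prime that is good for $\Lambda$ and does not
divide $w_1$. It satisfies \eqref{eq:ell} with $n_0$ in place of $n$. Let
$\sigma$ be the translation by $w_1/\ell$, and put
\[
 F=\M_{\Lambda[\ell]},\qquad
 u_\chi=g_{\chi^{-1}}\cdot(g_\chi|\sigma),\qquad
 Z=F(u_\chi:\chi\in\mathcal G).
\]
By Lemma \ref{lem:normal}, $F$ is stable under $\sigma$. Hence
$j|\sigma\in F$ and $u_\chi u_{\chi'}\in Fu_{\chi\chi'}$. So $Z$ is
spanned over $\Qb(j)$ by the elements $bu_\chi$ with $b\in A\cap F$. The
derivatives $d^ig_\chi/dj^i$ transform by $\chi$ under $\Lambda$, so their
products with $bg_{\chi^{-1}}$ lie in $F$. Thus conditions (1) and (2) of
Proposition \ref{prop:gain} hold.

Consider the homomorphism that sends $\chi$ to the character of
$\Gal(\M/\Mc)$ on $u_\chi$. If $\chi$ is in its kernel, then
$g_\chi|\sigma\in\Mc g_\chi$. By Lemmas \ref{lem:disjoint} and
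\ref{lem:goodchar}, this forces $g_\chi\in\Mc$, that is,
$\overline\chi=1$. So this homomorphism also takes at least $\ell_1$
values, and $D=[Z:F]\ge Y$.

Finally $\mu(F)\le4n_0\ell_1^3\ell^3$. So \eqref{eq:half} holds once
$C_1$ is large, and Proposition \ref{prop:gain} gives
\[
 h(f)\ge\frac{\log\ell}{24\,\ell\,\mu(F)}\gg\frac1{n_0Y^3\ell^4}
 \gg\frac1{n_0(\log3n_0)^{11}}. \qedhere
\]
\end{proof}

\section{Appendix}

Here we prove the count of primes used in Sections \ref{sec:index} and
\ref{sec:char}. We need a theorem of Pyber: a primitive permutation
group of degree $d\ge2$ has composition length $O(\log d)$, with an
absolute implied constant. A sharp form is proved in \cite{GPRV18}.

\begin{prop}\label{prop:good}
If $\G$ contains $-1$ and has index $\mu$ in $\SLZ$, then all but
$O(\log2\mu)$ primes are good for $\G$.
\end{prop}

\begin{proof}
Suppose that $\ell\ge5$ is not good. The image of $\G^*$ is then a proper
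normal subgroup of $\SL_2(\F_\ell)$, so it equals $\{\pm1\}$. Hence
$\operatorname{PSL}_2(\F_\ell)$ is a quotient of $G=\SLZ/\G^*$, which is
a transitive group of degree $\mu$. So it suffices to show that a
transitive group of degree $\mu\ge2$ has $O(\log\mu)$ isomorphism classes
of composition factors.

Take a system of minimal blocks, of size $d\ge2$, and let $G_1$ be the
kernel of the action on the set of blocks. The stabilizer of a block
induces a primitive group $G_2$ of degree $d$ on that block. The group
$G_1$ is a subdirect product of copies of a normal subgroup of $G_2$. So
each composition factor of $G_1$ is one of the $O(\log d)$ composition
factors of $G_2$. The quotient $G/G_1$ is transitive of degree $\mu/d$,
and the claim follows by induction.
\end{proof}

\begin{thebibliography}{GPRV18}

\bibitem[AD00]{AD00}
F.~Amoroso and R.~Dvornicich, \emph{A lower bound for the height in
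abelian extensions}, J. Number Theory \textbf{80} (2000), 260--272.

\bibitem[ASD71]{ASD71}
A.~O.~L. Atkin and H.~P.~F. Swinnerton-Dyer, \emph{Modular forms on
noncongruence subgroups}, Proc. Sympos. Pure Math., vol.~XIX, Amer. Math.
Soc., 1971, pp.~1--25.

\bibitem[BC22]{BC22}
J.-B. Bost and F.~Charles, \emph{Quasi-projective and formal-analytic
arithmetic surfaces}, arXiv:2206.14242.

\bibitem[Ber94]{Ber94}
G.~Berger, \emph{Hecke operators on noncongruence subgroups}, C. R. Acad.
Sci. Paris S\'er. I Math. \textbf{319} (1994), 915--919.

\bibitem[CDT25]{CDT25}
F.~Calegari, V.~Dimitrov, and Y.~Tang, \emph{The unbounded denominators
conjecture}, J. Amer. Math. Soc. \textbf{38} (2025), 627--702.

\bibitem[Dob79]{Dob79}
E.~Dobrowolski, \emph{On a question of Lehmer and the number of
irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979),
391--401.

\bibitem[GPRV18]{GPRV18}
S.~P. Glasby, C.~E. Praeger, K.~Rosa, and G.~Verret, \emph{Bounding the
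composition length of primitive permutation groups and completely
reducible linear groups}, J. London Math. Soc. (2) \textbf{98} (2018),
557--572.

\bibitem[Guo26]{Guo26}
E.~Guo, \emph{Quantitativity in the unbounded denominators conjecture},
arXiv:2612.00929.

\bibitem[KL09]{KL09}
C.~Kurth and L.~Long, \emph{On modular forms for some noncongruence
subgroups of $\SLZ$ II}, Bull. London Math. Soc. \textbf{41} (2009),
589--598; arXiv:0809.0020.

\bibitem[Lau94]{Lau94}
M.~Laurent, \emph{Linear forms in two logarithms and interpolation
determinants}, Acta Arith. \textbf{66} (1994), 181--199.

\bibitem[Ser68]{Ser68}
J.-P. Serre, \emph{Abelian $l$-adic representations and elliptic curves},
Benjamin, New York, 1968.

\bibitem[Shi71]{Shi71}
G.~Shimura, \emph{Introduction to the arithmetic theory of automorphic
functions}, Iwanami Shoten, Tokyo, 1971.

\bibitem[Tho89]{Tho89}
J.~G. Thompson, \emph{Hecke operators and noncongruence subgroups}, with
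a letter from J.-P. Serre, Group theory (Singapore, 1987), de Gruyter,
Berlin, 1989, pp.~215--224.

\end{thebibliography}

\end{document}
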